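\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\norm}{|\!|\!|}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\eop}{\hfill$\Box$\bigskip}

\begin{document}

\title{Characterizing Arbitrary Distortion\\ in Regular Mixed Tsirelson Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract:}
A regular mixed Tsirelson space $T(\theta_n,S_n)_{\N}$ with $\theta=\lim_n\theta_n^{1/n}$ is arbitrarily distortable if and only if either $\theta_n/\theta^n\to0$ or $\theta_n=\theta^n$ for some $n$. Thus the sufficient condition of Androulakis and Odell is also necessary, unless the space is a renorming of Tsirelson's space $T(\theta,S_1)$. In all remaining cases the distortion is at most $(33/\theta c)^2$, where $c=\limsup_n\theta_n/\theta^n$.

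\section{Introduction}

A Banach space is arbitrarily distortable if, for each $\lambda>1$, it has an equivalent norm whose ratio to the given norm varies by a factor of at least $\lambda$ on every infinite dimensional subspace. The first example is due to Schlumprecht \cite{S}. The first asymptotic $\ell_1$ example is a mixed Tsirelson space of Argyros and Deliyanni \cite{AD}. Androulakis and Odell \cite{AO} then proved that a regular space $X=T(\theta_n,S_n)_{\N}$ is arbitrarily distortable whenever $\phi_n=\theta_n/\theta^n$ tends to $0$. Leung and Tang \cite{LT1} gave a sufficient condition in terms of higher order $\ell_1$ spreading models. Kutzarova, Manoussakis and Pelczar-Barwacz \cite{KMP} treated the modified spaces with $\phi_n\searrow0$.

We determine exactly which regular spaces are arbitrarily distortable. Our principal result, in section~\ref{S:main}, is a converse to the theorem of \cite{AO}: if $\phi_n<1$ for all $n$ and $\phi_n\not\to0$, then $X$ is {\em not} arbitrarily distortable. No monotonicity of $(\phi_n)$ is assumed. For example, $T(c2^{-n},S_n)_{\N}$ is not arbitrarily distortable for any $0<c<1$. If $\phi_n=1$ for some $n$, then $X$ is a renorming of Tsirelson's space, whose distortion problem is discussed in \cite{OTW} and \cite{OT}. To complete the characterization we include, in section~\ref{S:T}, a proof that this space is arbitrarily distortable.

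For the converse we build repeated averages which can be superimposed in any number while the norm stays bounded. Given an equivalent norm, we superimpose so many pieces of nearly extremal vectors that every linear combination of the resulting blocks is nearly extremal. Section~\ref{S:comb} contains the two tools for this.

Several ingredients have earlier sources. Rapidly increasing averaging trees come from \cite{AD} and \cite{AO}. Interlaced averages were used to produce $\ell_\infty^n$'s in \cite{ADKM}, and Leung and Tang \cite{LT2} constrain norming trees by varying the complexity within a layer. Lemma~\ref{L:ramsey} is a standard kind of Ramsey argument (see \cite{DOSZ}, \cite{LAT}), and the final use of an ordinal index follows Bourgain \cite{B}.

\section{Preliminaries}

Scalars are real. The unit vector basis of $c_{00}$ is $(e_n)$. For a vector or functional $x$, $Ex$ is its restriction to $E\subseteq\N$ and $|x|$ is its coordinatewise modulus. The set of infinite subsets of $N$ is $[N]$. We write $Y\prec X$ if $Y$ is a block subspace of $X$. For an equivalent norm $\norm\cdot\norm$ put
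\[ D(Y,\norm\cdot\norm)=\sup\{\norm y\norm/\norm z\norm : y,z\in Y,\ \|y\|=\|z\|=1\}. \]
The space $X$ is {\em $\lambda$-distortable} if some equivalent norm has $D(Y,\norm\cdot\norm)\ge\lambda$ for all $Y\prec X$.

A {\em compact family} will mean a non-empty hereditary family of finite subsets of $\N$ such that no infinite set has all its initial segments in the family. Recall the Schreier families \cite{AA}. The family $S_0$ consists of the sets with at most one element. The members of $S_{\alpha+1}$ are the unions of sets $n\le F_1<\dots<F_n$ from $S_\alpha$. For a limit $\alpha$, fix $\alpha_n\nearrow\alpha$ and take the sets $F$ with $n\le F\in S_{\alpha_n}$ for some $n$. Sets $E_1<\dots<E_r$ are {\em $\alpha$-admissible} if $\{\min E_i\}_i\in S_\alpha$. Each $S_\alpha$ is compact and spreading, and for every $n$ the tree $\{F\in S_\alpha:n\le F\}$ has rank at least $\alpha$. The family $S_\alpha[S_1]$ of unions of $\alpha$-admissible sequences of members of $S_1$ is also compact.

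A sequence $(\theta_n)\subset(0,1)$ is {\em regular} if $\theta_n\searrow0$ and $\theta_{m+n}\ge\theta_m\theta_n$. The regular space $X=T(\theta_n,S_n)_{\N}$ is the completion of $c_{00}$ under the norm satisfying
\[ \|x\|=\|x\|_\infty\vee\sup_{k\ge1}\theta_k\|x\|_k,\qquad
\|x\|_k=\sup\Big\{\sum_i\|E_ix\|:(E_i)\text{ is $k$-admissible}\Big\}. \]
It is reflexive and $(e_n)$ is a $1$-unconditional basis \cite{AD}. Using only $k=1$, with weight $\theta$, gives Tsirelson's space $T(\theta,S_1)$. Note that $\|x\|_0=\|x\|$ and that, for $k\ge1$, $\|x\|_k$ is the supremum of $\sum_j\|E_jx\|_{k-1}$ over $1$-admissible sequences of intervals. We also put
\[ \|x\|_{N,k}=\sup\Big\{\sum_{l=1}^N\|I_lx\|_k: I_1<\dots<I_N\text{ are intervals}\Big\}. \]
Unlike the norms so denoted in \cite{AO}, these carry no factor $\theta_k$. Finally, set
\[ \theta=\lim_n\theta_n^{1/n}=\sup_n\theta_n^{1/n},\qquad \phi_n=\theta_n/\theta^n\le1,\qquad \phi_0=1,\qquad c=\limsup_n\phi_n. \]
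We quote two known results.

\begin{Thm}\label{T:known}
Let $X=T(\theta_n,S_n)_{\N}$ be regular.
\begin{itemize}
\item[(1)] {\rm\cite[Theorem 4.2(4) and its proof]{AO}} If $\lambda>1$ and $c<\theta_1/(2\lambda)$, then $X$ is $\lambda$-distortable.
\item[(2)] {\rm\cite[section 3]{LT2}} If $\phi_n=1$ for some $n\ge1$, then the formal identity is an isomorphism between $X$ and $T(\theta,S_1)$.
\end{itemize}
\end{Thm}

\section{Two combinatorial results}\label{S:comb}

In this section $X$ is regular and
\begin{equation}\label{E:hyp}
c>0,\qquad \phi_n<1\ \text{ for all }n\ge1.
\end{equation}
Since $\theta_n\to0$, this forces $\theta<1$.

\begin{Lem}\label{L:ramsey}
Let $\mathcal A$ be a family of non-empty finite sets, and suppose that every infinite subset of $M_0\in[\N]$ contains a member of $\mathcal A$. Suppose that each $F\in\mathcal A$ comes with a colouring of its elements, from a fixed finite set of colours, and with a functional $f_F$ from a fixed bounded subset of $X^*$. Then for each $\eps>0$ there are $L\in[M_0]$ and a family $\cB\subseteq\mathcal A$ of subsets of $L$ such that
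\begin{itemize}
\item[(1)] each $P\in[L]$ has exactly one initial segment in $\cB$;
\item[(2)] for $n\in F\in\cB$, the colour of $n$ in $F$ depends only on $F\cap[1,n)$;
\item[(3)] $\sum_{n\in L\setminus F}|f_F(e_n)|\le\eps$ for all $F\in\cB$.
\end{itemize}
\end{Lem}

\pf{Proof}
We use the theorem of Galvin and Prikry \cite{GP}: a Borel map from $[N]$ to a finite set is constant on $[N']$ for some $N'\in[N]$. It gives $N_0\in[M_0]$ such that every $P\in[N_0]$ has an initial segment in $\mathcal A$. Let $F(P)$ be the shortest one.

Given $l_1<\dots<l_{j-1}$, choose $N_j\in[N_{j-1}]$ beyond these integers so that, for each $s\subseteq\{l_1,\dots,l_{j-1}\}$, the following do not depend on $P\in[N_j]$, where $p=\min P$:
\begin{itemize}
\item whether $p\in F(s\cup P)$ and, if so, its colour;
\item whether $|f_{F(s\cup (P\setminus\{p\}))}(e_p)|>\eps2^{-j}$.
\end{itemize}
The last inequality must fail. Otherwise, for every $r$, some $f_F$ would exceed $\eps2^{-j}$ in modulus at the first $r$ coordinates of $N_j$. A weak$^*$ cluster point of these functionals would contradict the fact that $(e_n)$ is weakly null.

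Put $l_j=\min N_j$. Then $L=\{l_j\}_j$ and $\cB=\{F(P):P\in[L]\}$ have the required properties.\eop

The next definition isolates the consequence of (\ref{E:hyp}) that we need. Think of $g_t$ as a reward placed at level $t$ of a tree. The norm descends the tree in steps, paying a factor $\phi_k$ for a step of length $k$, and $\kappa_t$ counts the levels left in the current step. A gate offers a definite reward, but collecting it lowers a factor $Q$ which multiplies all later rewards.

\begin{Def}\label{D:gate}
Let $\xi_0,\dots,\xi_\ell$ be independent and uniformly distributed on $\mathbb Z/q\mathbb Z$. Functions $g_t=g_t(\xi_0,\dots,\xi_t)\in[0,1]$, $0\le t\le\ell$, form a $(C_0,\eps)$-gate with parameters $\ell,q$ if the following hold.
\begin{itemize}
\item[(G1)] There is a random finite sequence $0=t_0<t_1<\cdots$ in $[0,\ell]$ with
\[ \E\sum_{r\ge1}\phi_{t_1-t_0}\cdots\phi_{t_r-t_{r-1}}\,g_{t_r}\ge c/12, \]
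such that $\xi_0,\dots,\xi_t$ determine whether $t$ is a term and, if it is, which term (if any) follows it.
\item[(G2)] Let $(\Sigma_t)_{t\ge-1}$ be a filtration such that $\xi_t$ is $\Sigma_t$-measurable and independent of $\Sigma_{t-1}$. Let $\kappa_t\in\N\cup\{0\}$ and $Q_t$ be $\Sigma_{t-1}$-measurable, with $1\ge Q_0\ge\dots\ge Q_\ell\ge0$. Suppose that, for $t<\ell$,
\begin{align*}
&\kappa_{t+1}=\kappa_t-1&&\text{if }\kappa_t>0,\\
&Q_{t+1}\le\phi_k^{1/2}Q_t&&\text{if }\kappa_t=0\text{ and }k=\kappa_{t+1}+1\le2\ell.
\end{align*}
Then $\E\sum_tg_t\theta^{\kappa_t}Q_t\le C_0\,\E(Q_0-Q_\ell)+\eps$.
\end{itemize}
\end{Def}

\begin{Prop}\label{P:gate}
There is $C_0<\infty$ such that a $(C_0,\eps)$-gate exists for every $\eps>0$.
\end{Prop}

\pf{Proof}
In (G2), say that a step of length $\kappa_{t+1}+1$ starts at $t$ when $\kappa_t=0$. Let $s<t$. If $\kappa_s\ge t-s$, then $\kappa_t=\kappa_s-(t-s)$. Otherwise the last step starting before $t$ starts at or after $s+\kappa_s$ and ends at $t+\kappa_t$. Fix a large integer $n$.

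\medskip\noindent{\em Case 1: $c<1$.}
Then $\bar\phi=\sup_{k\ge1}\phi_k<1$. Take a set $G$ of $n$ positive integers $k$ with $\phi_k\ge c/2$, and let $q=n$, $\ell=\max G$. Use $\xi_0$ to choose $k\in G$ uniformly. Put $g_k=1$, and $g_t=0$ for $t\ne k$. The sequence $0<k$ gives (G1).

In (G2), the event $\kappa_0\ge k$ contributes at most $1/(n(1-\theta))$, because $\kappa_0$ and $k$ are independent. The event $\kappa_k>\ell$ contributes at most $\theta^n$. Outside these events a step of length at most $2\ell$ starts in $[0,k)$. Then $Q_k\le\bar\phi^{1/2}Q_0$, and so $Q_k\le(Q_0-Q_\ell)/(1-\bar\phi^{1/2})$. This proves (G2) for large $n$.

\medskip\noindent{\em Case 2: $c=1$.}
Call $k$ a {\em record} if $\phi_k=\max_{1\le j\le k}\phi_j$. By (\ref{E:hyp}) there are infinitely many records, and $\phi_k$ increases to $1$ along them. Let $\eta(k)$ be the largest power of $2$ not exceeding $1-\phi_k$, and let $\eta(0)=0$. Choose sets of records $G_1>G_2>\dots>G_n$, each of size $n$, on which $1-\phi_k\le1/n$. Choose $J\in\N$ so that $\sigma=1/(nJ)\le\min_{G_1}\eta$.

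We draw $k_1,\dots,k_{nJ}$ in $J$ rounds of $n$ draws each. If $r$ is the $s$-th draw of its round, put $p_r=\sigma$ for $s=1$ and $p_r=\eta(k_{r-1})$ for $s>1$. Let
\[ k_r=k\quad\text{with probability}\quad\frac{p_r}{n\,\eta(k)}\qquad(k\in G_s), \]
and let $k_r=0$ otherwise. This makes sense because $p_r\le\eta(k)$ on $G_s$. The conditional mean of $\eta(k_r)$ is $p_r$, so $\E\eta(k_r)=\E p_r=\sigma$.

Put $t_r=k_1+\dots+k_r$ and $\ell=nJ\max G_1$. Let $g_{t_r}=\eta(k_r)$ when $k_r>0$, and let $g_t=0$ at all other times. All the probabilities are rational. So for suitable $q$ we may regard $\xi_t$ as a tuple of $nJ$ independent variables $\xi_t^r$, and make the $r$-th draw with $\xi^r_{t_{r-1}}$.

For (G1) use the distinct values of $t_r$. With $Z=\sum_r\eta(k_r)$ we have
\[ \sum_r\phi_{k_1}\cdots\phi_{k_r}\eta(k_r)\ge\frac14\sum_r\phi_{k_1}\cdots\phi_{k_{r-1}}(1-\phi_{k_r})\ge\frac14(1-e^{-Z}). \]
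The $J$ rounds contribute independent summands to $Z$, each in $[0,1]$ with mean $1/J$. Hence $\E e^{-Z}\le(1-1/(2J))^J<2/3$, which gives (G1).

For (G2) let $W_r=\E\,\eta(k_r)\theta^{\kappa_{t_r}}Q_{t_r}$. The event $t_{r-1}=t$, and on it the values of $k_1,\dots,k_{r-1},\kappa_t,Q_t$, are determined by $\Sigma_{t-1}$ and $\xi_t^1,\dots,\xi_t^{r-1}$. So $k_r$ still has the displayed law when we also condition on $\kappa_{t_{r-1}}$ and $Q_{t_{r-1}}$. We split $W_r$ into three parts.
\begin{itemize}
\item The event $\kappa_{t_{r-1}}\ge k_r$ contributes at most $\sigma/(n(1-\theta))$, since on it $\kappa_{t_r}=\kappa_{t_{r-1}}-k_r$.
\item The event $\kappa_{t_r}>\kappa_{t_{r-1}}$ contributes at most $\theta\,\E\,p_r\theta^{\kappa_{t_{r-1}}}Q_{t_{r-1}}$. This is at most $\sigma$ for the first draw of a round, and equals $\theta W_{r-1}$ for the other draws.
\item Otherwise $\kappa_{t_r}\le\kappa_{t_{r-1}}<k_r$, so a step of length at most $k_r$ starts in $[t_{r-1},t_r)$. As $k_r$ is a record, $Q_{t_r}\le\phi_{k_r}^{1/2}Q_{t_{r-1}}\le(1-\eta(k_r)/2)Q_{t_{r-1}}$. This part is therefore at most $2\E(Q_{t_{r-1}}-Q_{t_r})$.
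\end{itemize}
Summing over $r$ gives
\[ (1-\theta)\sum_rW_r\le2\E(Q_0-Q_\ell)+\frac2{n(1-\theta)}, \]
and (G2) follows for large $n$.\eop

\section{The space $T(\theta_n,S_n)_{\N}$}\label{S:main}

We can now state the characterization.

\begin{Thm}\label{T:main}
A regular space $X=T(\theta_n,S_n)_{\N}$ is arbitrarily distortable if and only if either $\theta_n/\theta^n\to0$ or $\theta_n=\theta^n$ for some $n\ge1$.
\end{Thm}

It rests on two theorems.

\begin{Thm}\label{T:converse}
If $X$ is regular and satisfies {\rm(\ref{E:hyp})}, then for every equivalent norm $\norm\cdot\norm$ there is $Y\prec X$ with
\[ D(Y,\norm\cdot\norm)\le\Big(\frac{33}{\theta c}\Big)^2. \]
\end{Thm}

\begin{Thm}\label{T:T}
For $0<\theta<1$ the space $T(\theta,S_1)$ is arbitrarily distortable.
\end{Thm}

\pf{Proof of theorem~\ref{T:main}}
If $c=0$, apply theorem~\ref{T:known}(1). If $\phi_n=1$ for some $n\ge1$, apply theorem~\ref{T:known}(2) and theorem~\ref{T:T}. In the remaining case (\ref{E:hyp}) holds and theorem~\ref{T:converse} applies.\eop

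For instance, let $\theta_n=2^{-n}\max(2^{-n},c)$ with $0<c<1/8$. The supremum of the $\lambda$ for which $X$ is $\lambda$-distortable then lies between $1/(8c)$ and $(66/c)^2$. So this supremum can be finite and as large as we please.

The rest of this section proves theorem~\ref{T:converse}, and (\ref{E:hyp}) is assumed throughout.

If $c<1$, fix $n_0$ with $(\sup_{k\ge1}\phi_k)^{n_0/2}\le c$. If $c=1$, let $n_0=0$. Put $R=4^{n_0+1}/(c\theta_1)$. We choose a sparse set $M=\{m_1<m_2<\cdots\}$. For $m=m_i$ write $m^-=m_{i-1}$, where $m_0=1$, and $\eps_m=2^{-i-1}$. At the $i$-th step take a $(C_0,2^{-i-1})$-gate, to be called the gate of $m=m_i$. Then choose $m$ larger than both its parameters $\ell_m,q_m$, so that
\begin{gather}
\phi_m\ge c(1-\eps_m),\qquad\phi_k\le c(1+\eps_m)\ \text{ for }k\ge m,\label{E:M1}\\
\max(1/m,\theta^m)\,(m^-+2)!\,R^{m^-+2}\le\eps_m.\label{E:M2}
\end{gather}
Note that $\sum_{m\in M}\eps_m=1/2$.

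For a finite set $B$ let
\[ \pi(B)=\max\prod_j\max(2^{-|B_j|},c),\qquad w(B)=\theta^{|B|}\pi(B), \]
where the outer maximum is over all partitions of $B$ into successive sets $B_j\in S_1$, and $\pi(\emptyset)=1$. Spreading $B$ to the right does not decrease $w(B)$. For $A<B<\{n\}$, joining and cutting partitions gives
\begin{equation}\label{E:w}
\begin{gathered}
w(A)w(B)\le w(A\cup B)\le c^{-1}w(A)w(B),\\
\tfrac12\theta\,w(B)\le w(B\cup\{n\})\le\theta\,w(B).
\end{gathered}
\end{equation}

\begin{Def}
A frame is a finite set $F\subset M$, divided into nodes, marks and sites, with the following structure.
\begin{itemize}
\item[(F1)] The nodes form a tree with root $\min F$, and the order of $\N$ is a depth-first order of this tree, each node preceding its descendants. A non-terminal node $u$ has exactly $u!$ children. Each mark or site is said to belong to the last node before it.
\item[(F2)] If a mark $m$ belongs to $v$, then neither $v$ nor any descendant fewer than $2m$ levels below $v$ is terminal. The descendants $m+t$ levels below $v$, for $0\le t\le\ell_m$, form the window of $m$.
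\item[(F3)] Exactly one site belongs to each node lying in a window, and none to any other node. Each site has a sign.
\end{itemize}
\end{Def}

For a node $u$ let $B(u)$ be its set of proper ancestors and $d(u)=|B(u)|$ its level. Thus $d(u)\le u^-$. Put
\[ \pi(u)=\pi(B(u)),\qquad w(u)=w(B(u)),\qquad\mu(u)=\prod_{v\in B(u)}1/v!. \]
A {\em random branch} is obtained by repeatedly choosing a child uniformly. Started at the root, it passes through $u$ with probability $\mu(u)$. The window of $m$ lies in the levels $[m,3m)$. So, by (\ref{E:M2}), conditions (F1) and (F2) already make the windows of distinct marks disjoint.

Let the mark $m$ belong to $v$, and let $u$ be a node of its window $m+t$ levels below $v$. For $0\le j\le t$, consider the node $m+j$ levels below $v$ on the branch to $u$, and let $\xi_j$ be its rank among its siblings, modulo $q_m$. Put $g(u)=g_t(\xi_0,\dots,\xi_t)$, using the gate of $m$. Put $g(u)=0$ outside the windows. Every node after $m$ exceeds $q_m$, so along a random branch through $v$ the $\xi_j$ are independent and uniform. The vector of the frame is
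\[ x_F=\sum_u\pm\frac{g(u)\mu(u)}{w(u)}\,e_{s(u)}, \]
where $u$ runs over the nodes having a site $s(u)$, and the sign is that of the site.

Let $F_u$ consist of $u$, its descendants, and everything belonging to these nodes. If no mark belongs to a proper ancestor of $u$, then $F_u$ is a frame, and (\ref{E:w}) gives
\begin{equation}\label{E:sub}
\frac{w(u)}{\mu(u)}|F_ux_F|\le|x_{F_u}|\le\frac1c\,\frac{w(u)}{\mu(u)}|F_ux_F|.
\end{equation}
For a compact family $\cF$, a frame is {\em $\cF$-deep} if $B(v)\notin\cF$ whenever a mark belongs to $v$.

The point of the next estimate is that it does not depend on the number of marks on a branch.

\begin{Lem}\label{L:upper}
The norms $\|x_F\|$ are bounded uniformly over all frames $F$.
\end{Lem}

\pf{Proof}
Fix $F$. For each node $u$ put
\[ y_u=\frac{\theta^{d(u)}}{\mu(u)}F_ux_F,\qquad a(u)=\frac{g(u)}{\pi(u)},\qquad V_k(u)=\theta^k\|y_u\|_{u^-,k}, \]
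and let $\Lambda=\max_u4^{-d(u)}\|y_u\|$. It suffices to bound $\Lambda$. Write $\Av_v$ for the average over the children $v$ of $u$, taken to be $0$ if $u$ is terminal. We first find integers $1\le k(v)\le v^-$ such that
\begin{equation}\label{E:rec}
\begin{aligned}
V_k(u)&\le\theta^ka(u)+\Av_vV_{k-1}(v)+\eps_u(1+\Lambda)\qquad(1\le k\le u^-),\\
V_0(u)&\le a(u)+\Av_v\phi_{k(v)}V_{k(v)-1}(v)+\eps_u(1+\Lambda).
\end{aligned}
\end{equation}

Let $N=u^-$ and $0\le k\le N$. The site of $u$ accounts for the first term. The rest of $y_u$ is $z=(\theta\,u!)^{-1}\sum_vy_v$. Choose intervals $I_l$ attaining $\|z\|_{N,k}$, omitting those with $I_lz=0$. If $k\ge1$, put $k_l=k$ and $c_l=1$. If $k=0$, set aside the intervals with $\|I_lz\|=\|I_lz\|_\infty$, and for the others write $\|I_lz\|=c_l\|I_lz\|_{k_l}$ with $c_l=\theta_{k_l}$. In either case $c_l\|\cdot\|_{k_l}\le\theta_1^{-N}\|\cdot\|$. Write
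\[ \|I_lz\|_{k_l}=\sum_j\|E_{lj}z\|_{k_l-1}, \]
where $(E_{lj})_j$ is a $1$-admissible sequence of subintervals of $I_l$ beginning at a point $p_l\in\supp z$.

Call a child $v$ exceptional if $F_v$ contains some $p_l$, or if for some $l$ it is one of the last two children with $v^-<k_l$. There are at most $3N$ exceptional children. Together with the intervals set aside, they contribute at most
\[ 4N^2\theta_1^{-N}4^{N+1}\Lambda/(\theta\,u!)\le\eps_u\Lambda. \]

For any other child $v$, the set $F_v$ meets the $E_{lj}$ for at most one $l$. For that $l$ we have $p_l\le v^-$, so there are at most $v^-$ sets $E_{lj}$. If $k_l\le v^-$, then $v$ contributes at most $c_l(\theta\,u!)^{-1}\|y_v\|_{v^-,k_l-1}$ to $\|z\|_{N,k}$. This gives its term in (\ref{E:rec}), with $k(v)=k_l$ in the case $k=0$.

If $k_l>v^-$, then $k=0$, and the next sibling $m$ of $v$ satisfies $m<k_l$. The vector $y_v$ has at most $m^-$ non-zero coordinates, each of modulus at most $(2/\theta)^{m^-}$. So by (\ref{E:M2}) it contributes at most $\theta^m\|y_v\|_{\ell_1}/u!\le\eps_u/u!$. Put $k(v)=1$ wherever it is still undefined. This proves (\ref{E:rec}).

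\medskip
Now fix a node $u_d$ of level $d$, and let $u_d,u_{d+1},\dots$ be a random branch starting from it. Put $\kappa_d=0$. If $\kappa_t>0$, put $\kappa_{t+1}=\kappa_t-1$. If $\kappa_t=0$, put $\kappa_{t+1}=k(u_{t+1})-1$ and say that a step of length $k(u_{t+1})$ starts at $t$. Call this step {\em short} if its length is at most $3t$.

Let $P_t$ be the product of $\phi_k$ over the lengths $k$ of all steps starting before $t$. Let $Q_t$ be the product of $\phi_k^{1/2}$ over the short ones among them. Since $\kappa_t\le u_t^-$, we may iterate (\ref{E:rec}) to get
\begin{equation}\label{E:iter}
\|y_{u_d}\|\le\E\sum_{t\ge d}g(u_t)\theta^{\kappa_t}\frac{P_t}{\pi(u_t)}+\frac{1+\Lambda}2.
\end{equation}

We claim that
\begin{equation}\label{E:PQ}
P_t/\pi(u_t)\le2^{d+1}c^{-2}Q_t.
\end{equation}
This is clear if $c=1$, so let $c<1$. Put $T_0=d$ and $T_{j+1}=T_j+u_{T_j}$, and let $T_r\le t<T_{r+1}$. The nodes of the branch in the levels $[T_j,T_{j+1})$ form a member of $S_1$, so $\pi(u_t)\ge2^{-d}c^{r+1}$.

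For $1\le j<r$ consider the steps starting in $[T_j,T_{j+1})$. If one of them is not short, its length exceeds $m=u_{T_{j-1}}$, and it contributes a factor of at most $c(1+\eps_m)$ to $P_t/Q_t$. Suppose instead that all are short. Any step starting before $T_j$ has length at most $u_{T_j}^-$, so the first step under consideration starts by time $2u_{T_j}^-$. A short step at most quadruples the time, and $T_{j+1}\ge u_{T_j}$. By (\ref{E:M2}) there are therefore at least $n_0$ of these steps, and together they contribute a factor of at most $c$. Hence $P_t/Q_t\le2c^{r-1}$, which proves (\ref{E:PQ}).

It remains to estimate $\E\sum_{t\ge d}g(u_t)\theta^{\kappa_t}Q_t$. Windows beginning at a level at most $d$ end by level $2d$, so they contribute at most $d+1$. For the window of a mark $m$ beginning at a level $s>d$, condition on $u_{s-1}$, assumed to descend from the node to which $m$ belongs. Apply (G2) to $\kappa_{s+t-1}$ and $Q_{s+t-1}$, $0\le t\le\ell_m$, with $\Sigma_t=\sigma(u_{s+t})$. Its hypotheses hold because a step of length at most $2\ell_m\le2m$ starting at a time at least $m-1$ is short. Note also that $\theta^{\kappa_t}Q_t\le\theta^{-1}\theta^{\kappa_{t-1}}Q_{t-1}$.

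Along any branch, the decreases of $Q$ over the different windows add up to at most $1$. Thus
\[ \E\sum_{t\ge d}g(u_t)\theta^{\kappa_t}Q_t\le d+1+(C_0+1)/\theta. \]
With (\ref{E:iter}) and (\ref{E:PQ}) this gives $\Lambda\le C+(1+\Lambda)/2$, where $C$ does not depend on $F$.\eop

\begin{Lem}\label{L:lower}
For every compact family $\cF$ and every $N\in[M]$ there is an $\cF$-deep frame $F\subset N$ with $\|x_F\|\ge c^2/24$.
\end{Lem}

\pf{Proof}
Build $F$ in depth-first order from the elements of $N$. On a branch $u_0,u_1,\dots$ put $T_0=0$ and $T_{j+1}=T_j+u_{T_j}$. At the first node $v=u_{T_r}$ with $B(v)\notin\cF$, attach a mark $m$ and continue for exactly $2m$ more levels, supplying the required sites. By compactness and K\"onig's lemma the construction ends.

Every $u$ below such a $v$ has $\pi(u)\le c^r$. Indeed, take a partition of $B(u)$ into successive members of $S_1$, and let $j<r$. A set starting before level $T_j$ has at most $u_{T_j}^-$ elements. So the sets starting in the levels $[T_j,T_{j+1})$ have at least $u_{T_j}-u_{T_j}^-\ge\log_2(1/c)$ elements in all, and they contribute a factor of at most $c$.

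For a node $u$ let $F'_u$ be the union of the sets $F_{u'}$ over its children $u'$. By (\ref{E:M2}), every element of $M$ after $u$ is at least $2\cdot u!$. Hence, as $u'$ runs over the descendants $k$ levels below $u$, the sites of the $u'$ and the non-empty sets $F'_{u'}$ together form a $k$-admissible sequence. This gives
\[ \|F'_ux_F\|\ge\theta_k\sum_{u'}\Big(\frac{g(u')\mu(u')}{w(u')}+\|F'_{u'}x_F\|\Big). \]
Use this with $k=u_{T_j}$ at $u_{T_j}$ for $j<r$, with $k=m$ at $v$, and then with the steps given by (G1). By (\ref{E:M1}), the first $r+1$ factors $\phi_k$ have product at least $c^{r+1}/2$. Therefore
\[ \|x_F\|\ge\sum_v\mu(v)\cdot\frac c2\cdot\frac c{12}=\frac{c^2}{24}, \]
where the sum is over the nodes carrying a mark.\eop

Fix an equivalent norm $\norm\cdot\norm$. We normalize the two norms so that they have about the same size on deep frames.

For $\nu=\|\cdot\|$ or $\norm\cdot\norm$, let $\rho_\nu(\cF,N)$ be the supremum of $\nu(x_F)$ over the $\cF$-deep frames $F\subset N$. By the last two lemmas these numbers are bounded above and bounded away from $0$. They do not increase when $\cF$ grows or $N$ shrinks. Choose a pair $(\cF,N)$ at which $\rho_{\|\cdot\|}$ is less than twice its infimum. Then do the same for $\norm\cdot\norm$, using only subsets of the chosen $N$, and take the union of the two families.

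We obtain a compact family $\cF_0$, a set $M_0\in[M]$, and positive multiples $\nu_1$ of $\|\cdot\|$ and $\nu_2$ of $\norm\cdot\norm$ such that, for $a=1,2$:
\begin{itemize}
\item[(N1)] $\nu_a(x_F)\le2$ for every $\cF_0$-deep frame $F\subset M_0$;
\item[(N2)] for every compact $\cF$ and every $N\in[M_0]$, some $\cF$-deep frame $F\subset N$ has $\nu_a(x_F)>1$.
\end{itemize}
Let $K$ bound $\nu_1(x_F)$ and $\nu_2(x_F)$ over all frames. After deleting finitely many elements, we may assume that $m^-\ge K$ for all $m\in M_0$.

\begin{Prop}\label{P:alpha}
For every $\alpha<\omega_1$ there are $i_*\in\N$ and a block sequence $(x_i)_{i\ge i_*}$ of non-zero vectors of frames such that
\begin{equation}\label{E:goal}
\frac{\theta c}{33}\,\nu_1(x)\le\nu_2(x)\le\frac{33}{\theta c}\,\nu_1(x)
\end{equation}
whenever $i_*\le I\in S_\alpha$ and $x\in\operatorname{span}(x_i)_{i\in I}$.
\end{Prop}

\pf{Proof}
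Fix a small $\eps>0$ and a large $i_*$ with $\theta^{i_*}\le1/2$. Both depend only on the norms and are specified at the end. Let $\cH=S_\alpha[S_1]$, and let $\cF$ be the compact family $\{A\cup B:A\in\cH,\ B\in\cF_0\}$.

\medskip\noindent{\em Good nodes.}
Fix $a\in\{1,2\}$. On each subset $F$ of $M_0$ which admits it, choose the structure of an $\cF$-deep frame and a functional $f_F$ of $\nu_a$-dual norm $1$ with $f_F(x_F)>1$. Change the signs of the sites so that they agree with $f_F$. Put $h(u)=f_F(F_ux_F)/\mu(u)$, and call $u$ {\em good} if
\[ h(u)\ge\tfrac12+2^{-d(u)-1}. \]
The root is good. If $u$ is good and $B(u)\in\cH$, then no mark belongs to $u$ or to its ancestors. So $F_u$ is a frame, it is $\cF_0$-deep by the choice of $\cF$, and (\ref{E:sub}) gives
\begin{equation}\label{E:good}
f_F(x_{F_u})\ge w(u)/2.
\end{equation}

Such a node $u$ also has at least $2(u^-)!$ good children. To see this, let $d=d(u)$. The number $h(u)$ is the average of $h(v)$ over the children $v$, and $h(v)\le K/w(v)\le K(2/\theta)^{d+1}$ by (\ref{E:sub}). So the proportion of good children is at least $(\theta/4)^{d+1}/(2K)$. Now use (\ref{E:M2}) and $d,K\le u^-$.

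\medskip\noindent{\em Runs.}
Colour each element of a chosen frame by its kind (terminal node, non-terminal node, mark, positive site or negative site) and by whether it is a good node. By (N2) we may apply lemma~\ref{L:ramsey} for $a=1$ and then for $a=2$. We get one set $L\in[M_0]$ and two families $\cB_1,\cB_2$.

A {\em run} for $\nu_a$ is an initial segment of a member of $\cB_a$. It is {\em complete} if it belongs to $\cB_a$. An incomplete run can be continued by any larger element of $L$, and every way of continuing it becomes complete after finitely many steps. By part (2) of the lemma and (F1), the colour of the next element and its place in the tree are known before that element is chosen. In particular, if it is to be a node $u$, then $B(u)$ and $w(u)$ are known.

\medskip\noindent{\em Construction.}
A {\em plan} consists of an index $a\in\{1,2\}$ and a sequence $(i_j,\tau_j,s_j)_{j=1}^n$, where
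\[ i_*\le i_1<\dots<i_n,\qquad\{i_1,\dots,i_n\}\in S_\alpha,\qquad s_j=\pm1, \]
and $\tau_j$ is a power of $2$ in $[\theta^{i_j},1/2]$. Its predecessor is obtained by deleting the last triple. The two plans with $n=0$ are given the empty run. The finitely many plans with $i_n=i$ are treated at stage $i$, for $i=i_*,i_*+1,\dots$.

Throughout the construction, new integers are drawn in increasing order from the second, fourth, sixth, \dots\ elements of $L$. Those drawn at stage $i$ are at least $i$. Each stage has two phases.

In the {\em search phase} we take the plans with $i_n=i$ one at a time. If the predecessor has failed, so does the plan. Otherwise extend a copy of the predecessor's run by new integers until its next element is to be a good non-root node $z$ with
\begin{equation}\label{E:select}
B(z)\in\cH,\qquad w(z)\le\tau_n<w(\text{parent of }z).
\end{equation}
If the run becomes complete first, the plan {\em fails}. The Claim below shows that plans with $n=1$ never fail.

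In the {\em merging phase} we apply the following recursive procedure to the runs of all the plans of this stage that have not failed. Append one common new integer $u$ to all the runs. Then, for each run in turn, append new integers to that run alone for as long as its next element is a mark or a site. Finally, if $u$ is non-terminal in some of the runs, apply the procedure $u!$ times in succession to those runs.

This process ends. It appends to each run exactly the subframe rooted at the first common node $z$, which we call the {\em selected} node of the stage. Let $H_i$ be the union of these subframes, with the signs in each multiplied by the $s_n$ of its plan. It satisfies (F1) and (F2). Different runs have different marks, so their windows are disjoint, and (F3) holds too. Thus $H_i$ is an $\cF_0$-deep frame.

Put $x_i=x_{H_i}$. A node has the same ancestors and the same rank among its siblings in $H_i$ as in any of the subframes containing it. So $x_i$ is the sum of the vectors of the subframes, taken with the signs $s_n$, and these vectors have disjoint supports.

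\pf{Claim:}
If a plan fails, there are $b_j\ge0$, for $j<n$, with $\sum_{j<n}b_j\tau_j\ge1$, such that both $\nu_1$ and $\nu_2$ are at most $2/c$ on all the vectors $\sum_{j<n}\pm b_jx_{i_j}$.

\medskip
We may assume that the predecessor did not fail. The run of the plan is then a complete frame $F$, with selected nodes $z_1<\dots<z_{n-1}$. For $m\in F$, write $j(m)=j$ if $m$ was appended at stage $i_j$. Call a node $v$ {\em open} if it is good, its parent (if any) is open, and
\[ w(v)>\tau_{j(m)}\quad\text{for all }m\in F_v. \]
The root is open. Selected nodes are not open, so all open nodes were drawn in search phases.

Let $v$ be open. For each $j$, the nodes $v'\in B(v)\cup\{v\}$ with $j(v')=j$ satisfy $\theta^{d(v')}\ge w(v')>\theta^{i_j}$ and $v'\ge i_j$. So they form a member of $S_1$ lying in $[i_j,\infty)$. Hence $B(v)\cup\{v\}\in\cH$. In particular, $v$ has at least $2(v^-)!$ good children.

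Let $u<u'$ be consecutive good children of $v$, and suppose that $u$ is neither open nor selected. We show that $u'$ is selected. There is $m\in F_u$ such that $j=j(m)$ satisfies
\[ w(u')=w(u)\le\tau_j<w(v). \]
The node $u'$ comes after $m$ and meets the requirements of the search at stage $i_j$. So that search stopped, at a node $z_j\le u'$, and $m\le\max F_{z_j}$. Now $z_j$ is not $v$ or an ancestor of $v$, because their weights exceed $\tau_j$. It is not a proper descendant of a child of $v$, because its parent has weight greater than $\tau_j$. So $z_j$ is a good child of $v$ in $[u,u']$, and therefore $z_j=u'$.

Thus each open $v$ has at least $(v^-)!$ children which are open or selected. Let $\hat v\le v^-$ be the element of $L$ just before $v$, which was never drawn. Starting from the root, keep exactly $\hat v!$ open or selected children of each open node kept. This gives a finite tree all of whose terminal nodes are selected, which is impossible if $n=1$.

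In this tree replace each open $v$ by $\hat v$, and each selected $z_j$ by the whole frame $H_{i_j}$. The depth-first order is preserved, so the result is an $\cF_0$-deep frame $G\subset M_0$. Put $b_j=\mu_G(z_j)/w_G(z_j)$ if $z_j$ was kept, and $b_j=0$ otherwise. The ancestors of $z_j$ have moved to the left, so $w_G(z_j)\le w_F(z_j)\le\tau_j$. Hence
\[ \sum b_j\tau_j\ge\sum\mu_G(z_j)=1. \]
By (\ref{E:sub}), $\sum b_j|x_{i_j}|\le c^{-1}|x_G|$. So $c\sum\pm b_jx_{i_j}$ is a convex combination of vectors obtained from $x_G$ by changing signs of sites. Now (N1) proves the Claim.

\medskip\noindent{\em The estimate.}
Apply (\ref{E:good}), (\ref{E:select}) and (\ref{E:w}) to the plan with $a=1$ and the single triple $(i,1/2,1)$. Since $\nu_1$ is $1$-unconditional, we get $\nu_1(x_i)\ge\theta/8$.

Let $i_*\le I\in S_\alpha$, $x=\sum_{i\in I}\gamma_ix_i$ and $\{a,b\}=\{1,2\}$. Take $\varphi$ of $\nu_b$-dual norm $1$ with $\varphi(x)=\nu_b(x)$, and put $\beta_i=|\varphi(x_i)|$. By (N1), $\beta_i\le2$. Let $i_1<\dots<i_n$ be the elements $i\in I$ with $c\beta_i/8\ge\theta^i$. Choose powers of $2$ and signs with
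\[ c\beta_{i_j}/8\le\tau_j\le c\beta_{i_j}/4,\qquad s_j\gamma_{i_j}=|\gamma_{i_j}|. \]
With the index $a$ these form a plan. It does not fail, since otherwise the Claim would give $2/c\ge\sum b_j\beta_{i_j}\ge4/c$.

Complete its run to some $F\in\cB_a$, using integers beyond $\supp x$, and let $z_j$ be its selected nodes. Then $Fx=\sum_j|\gamma_{i_j}|x_{F_{z_j}}$. By (\ref{E:good}), (\ref{E:select}) and (\ref{E:w}),
\[ f_F(x_{F_{z_j}})\ge\theta\tau_j/4\ge\theta c\beta_{i_j}/32. \]
Part (3) of lemma~\ref{L:ramsey} controls $f_F$ on the rest of $x$. Therefore
\[ \nu_a(x)\ge f_F(x)\ge\frac{\theta c}{32}\Big(\nu_b(x)-\frac{8\theta^{i_*}}{c(1-\theta)}\max_i|\gamma_i|\Big)-\eps\|x\|_\infty. \]
Here $\max_i|\gamma_i|\le8\nu_1(x)/\theta$ and $\|x\|_\infty\le\|x\|$. So if $i_*$ is large enough and $\eps$ small enough, depending only on the norms, then $\nu_a(x)\ge\theta c\,\nu_b(x)/33$.\eop

\pf{Proof of theorem~\ref{T:converse}}
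Consider the tree of all finite block sequences of non-zero vectors of frames on whose span (\ref{E:goal}) holds. It is countable, so if it had no infinite branch it would have countable rank. By proposition~\ref{P:alpha} its rank would be at least $\alpha$ for every $\alpha<\omega_1$. Hence it has an infinite branch, and the closed span of this branch is the required $Y$.\eop

\section{The space $T(\theta,S_1)$}\label{S:T}

In this section $\|\cdot\|$ is the norm of $T=T(\theta,S_1)$, and we abbreviate $\|x\|_{N,0}$ to $\|x\|_{(N)}$.

A {\em norming tree} is a finite rooted tree labelled by finite intervals, in which the children of a node $I$ are at most $\min I$ successive subintervals of $I$ and the leaves are singletons. Its functional is $f=\sum\theta^{d(i)}e_i^*$, summed over the leaves $\{i\}$, where $d(i)$ is the level of the leaf. We use the same letter for the tree and its functional. These functionals are closed under restriction, and $\|x\|=\max_ff(|x|)$ for $x\in c_{00}$.

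The first lemma uses a regrouping device that goes back to \cite{CJT}.

\begin{Lem}\label{L:max}
For any norming trees $f$ and $g$ we have $(f\vee g)(|x|)\le\|x\|_{(5)}$.
\end{Lem}

\pf{Proof}
We show by induction on the heights that $f\vee g$ is a sum of at most five successive functionals of norming trees. If one of $f,g$ is some $e_i^*$, three suffice.

Otherwise let $m$ be the larger of $\min\supp f$ and $\min\supp g$. Then $f=\theta\sum f_j$ and $g=\theta\sum g_j$, each with at most $m$ terms. On $[1,m)$, $f\vee g$ is a restriction of $f$ or of $g$. Cut $[m,\infty)$ into at most $2m$ intervals, each meeting the support of at most one $f_j$ and at most one $g_j$. By induction, $f\vee g$ on $[m,\infty)$ is $\theta$ times a sum of at most $10m$ successive non-zero functionals of norming trees. Taking the first $m$ of these, then the next $2m$, $4m$ and $8m$, gives at most four $1$-admissible groups.\eop

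Fix $K=2^p$ so large that $\delta=\theta^K/(1-\theta)<1$. For a leaf $i$ of $f$ and $t\in\mathbb Z\cup\{\infty\}$, let $D_i^f(t)$ be the number of proper ancestors $I$ of this leaf with $\min I\le t$.

\begin{Lem}\label{L:splice}
Let $B(f,g)$ be the set of common leaves $i$ of $f$ and $g$ such that $D^g_i(t+1)>2D^f_i(t)+K$ for some $t\in\mathbb Z$. The restriction of $g$ to $B(f,g)$ has norm at most $\delta$.
\end{Lem}

\pf{Proof}
Let $B_j$ be the set of $i$ for which this happens with $D^f_i(t)=j$. For $i\in B_j$, let $I$ be the node of level $j$ on its branch in $f$, and $J$ the node of level $2j+K$ on its branch in $g$. Either $I$ is the leaf $\{i\}$, or $\min J\le t+1\le\min I\le i$. In both cases $\min I\in J$, so $I$ determines $J$.

Therefore $g$ restricted to $B_j\cap I$ has norm at most $\theta^{2j+K}$. The nodes $I$ of level $j$ satisfy $\sum_I\|Ix\|\le\theta^{-j}\|x\|$, so $g$ restricted to $B_j$ has norm at most $\theta^{j+K}$. Now sum over $j\ge0$.\eop

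For $L\in\N$, the {\em $L$-orbit} of a leaf $i$ of $f$ is the decreasing sequence
\[ t_0=\infty,\qquad t_{k+1}=\min\{t_k-1,\ \lfloor\log_2(D_i^f(t_k)+L)\rfloor\}. \]
The {\em type} of the leaf is the least term of its $K$-orbit that exceeds $p$.

Let $i$ be a common leaf of $f$ and $g$ outside $B(f,g)\cup B(g,f)$. Then $D^g_i(t+1)+K\le2(D_i^f(t)+K)$ for all $t$, and the same holds with $f$ and $g$ exchanged. By induction, corresponding terms of the two $K$-orbits differ by at most $1$. So $i$ cannot have type $p+2$ in $f$ and type $p+4$ in $g$. Consequently
\begin{equation}\label{E:min}
\|f\wedge g\|_{T^*}\le2\delta
\end{equation}
whenever all leaves of $f$ have type $p+2$ and all leaves of $g$ have type $p+4$.

\begin{Lem}\label{L:type}
For $n>p$ and $Y\prec T$ there are $x\in Y$ and a norming tree $f$, all of whose leaves have type $n$, such that $\|x\|_{(5)}\le1+\delta$ and $f(|x|)\ge1-\delta$.
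\end{Lem}

\pf{Proof}
Using long $\ell_1$-averages (see \cite{OTW}), choose a normalized block sequence $(y_j)$ in $Y$ with $\|y_j\|_{(j)}\le1+1/j$. Let $f_j$ be a norming tree whose root begins at $\min\supp y_j$, with $f_j(|y_j|)=1$. The numbers $f_j(e_i)|y_j(i)|$ define a probability $P_j$ on its leaves. We first prove the following.
\begin{quote}
$(*)$ For each $L$ there is $b(L)\ge\log_2L$ such that, for every $s>b(L)$, there are infinitely many $j$ for which the $L$-orbit avoids $(b(L),s]$ with $P_j$-probability at least $1-\delta$.
\end{quote}
Let $\tau_j\ge0$ be the largest term of the orbit below $\min\supp y_j$. The next term is at most $\log_2L$. Along a subsequence, $P_j(\tau_j=t)$ converges for every $t$, and the limits have sum at most $1$. Choose $b(L)\ge\log_2L$ so that their sum over $t>b(L)$ is less than $\delta$. This gives $(*)$.

We also need an estimate of the kind used in \cite{AO}. If $z_1<\dots<z_q$, $N_1\ge1$, and $N_j\ge\max\supp z_{j-1}$ for $j>1$, then
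\begin{equation}\label{E:ris}
\Big\|\frac1{\theta q}\sum_jz_j\Big\|_{(N)}\le\Big(1+\frac N{\theta q}\Big)\max_j\|z_j\|_{(N_j)}.
\end{equation}
To see this, apply the norm formula to $\sum z_j$ on each of the $N$ intervals. If the supremum norm is attained, the interval contributes at most $\max\|z_j\|$. Otherwise the first block met by the admissible sets contributes at most its norm, and each later block $z_j$ contributes at most $\theta\|z_j\|_{(N_j)}$. A block occurs as a later block for at most one of the intervals, and (\ref{E:ris}) follows.

Let $r=2^n-K$. We build a tree in depth-first order. Each non-terminal node receives a label $q>n$, larger than all integers used before, and has $q$ children. The nodes of levels $0,\dots,r-1$ are non-terminal. On reaching a node of level $r$, choose $r'\ge1$ so that, with $L=K+r+r'$, the number $\lfloor\log_2L\rfloor$ exceeds all earlier labels. Give this node a label greater than $b(L)$, and continue its subtree down to level $r+r'$. At each node of that level, take $s$ larger than all integers used so far, and place there a vector $y_j$, supported beyond $s$, given by $(*)$.

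The vector of a node with label $q$ is $(\theta q)^{-1}$ times the sum of the vectors of its children. Let $x$ be the vector of the root. At each node use (\ref{E:ris}), with $N\ge5$ a bound for the integers used before that node. If the labels and the indices $j$ are chosen to grow fast enough, this gives $\|x\|_{(5)}\le1+\delta$.

To define $f$, replace each node with label $q$ by the interval from $q$ to the end of the support of its vector. Graft $f_j$ in place of $y_j$, keeping only the leaves whose $L$-orbit avoids $(b(L),s]$. Then $f(|x|)\ge1-\delta$.

For a retained leaf $i$ and $t>s$ we have $D_i^f(t)+K=D_i^{f_j}(t)+L$. So its $K$-orbit in $f$ agrees with its $L$-orbit in $f_j$ up to and including the first term $t\le s$. This term satisfies $\lfloor\log_2L\rfloor\le t\le b(L)$. Hence $t>n$ and $D^f_i(t)=r$, so the next term is $n$. Since $D_i^f(n)=0$, the term after that is $p$. The leaf therefore has type $n$.\eop

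\pf{Proof of theorem~\ref{T:T}}
Define an equivalent norm by
\[ \norm x\norm=\delta\|x\|+\sup\{f(|x|):\text{all leaves of $f$ have type }p+2\}. \]
Let $Y\prec T$. Lemma~\ref{L:type} with $n=p+2$ gives $x\in Y$ with $\norm x\norm/\|x\|\ge(1-\delta)/(1+\delta)$. With $n=p+4$ it gives $y\in Y$ and a norming tree $g$. For every $f$ in the supremum, lemma~\ref{L:max} and (\ref{E:min}) yield
\[ f(|y|)=(f\vee g+f\wedge g-g)(|y|)\le(1+2\delta)(1+\delta)-(1-\delta)\le6\delta. \]
So $\norm y\norm/\|y\|\le\delta+6\delta/(1-\delta)$. Since $\delta\to0$ as $K\to\infty$, the space $T$ is arbitrarily distortable.\eop

Under (\ref{E:hyp}), theorems~\ref{T:known} and~\ref{T:converse} place the best distortion constant of $X$ between $\theta_1/(2c)$ and $(33/\theta c)^2$. We have not determined its exact order.

\bigskip\noindent
{\bf Question} Can the bound in theorem~\ref{T:converse} be replaced by $C/c$, with $C$ depending only on $\theta_1$?

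\begin{thebibliography}{ADKM}

\bibitem[AA]{AA} D. Alspach, S. Argyros, {\em Complexity of weakly null sequences}, Dissertationes Math. {\bf 321} (1992).

\bibitem[AO]{AO} G. Androulakis, E. Odell, {\em Distorting mixed Tsirelson spaces}, Israel J. Math. {\bf 109} (1999), 125--149; arXiv:math/9604217.

\bibitem[AD]{AD} S. Argyros, I. Deliyanni, {\em Examples of asymptotic $\ell_1$ Banach spaces}, Trans. Amer. Math. Soc. {\bf 349} (1997), 973--995.

\bibitem[ADKM]{ADKM} S. Argyros, I. Deliyanni, D. Kutzarova, A. Manoussakis, {\em Modified mixed Tsirelson spaces}, J. Funct. Anal. {\bf 159} (1998), 43--109.

\bibitem[B]{B} J. Bourgain, {\em On convergent sequences of continuous functions}, Bull. Soc. Math. Belg. S\'er. B {\bf 32} (1980), 235--249.

\bibitem[CJT]{CJT} P. G. Casazza, W. B. Johnson, L. Tzafriri, {\em On Tsirelson's space}, Israel J. Math. {\bf 47} (1984), 81--98.

\bibitem[DOSZ]{DOSZ} S. J. Dilworth, E. Odell, Th. Schlumprecht, A. Zs\'ak, {\em Partial unconditionality}, Houston J. Math. {\bf 35} (2009); arXiv:math/0510609.

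\bibitem[GP]{GP} F. Galvin, K. Prikry, {\em Borel sets and Ramsey's theorem}, J. Symbolic Logic {\bf 38} (1973), 193--198.

\bibitem[KMP]{KMP} D. Kutzarova, A. Manoussakis, A. Pelczar-Barwacz, {\em Isomorphisms and strictly singular operators in mixed Tsirelson spaces}, J. Math. Anal. Appl. {\bf 388} (2012); arXiv:1107.2810.

\bibitem[LT1]{LT1} D. H. Leung, W.-K. Tang, {\em $\ell^1$-spreading models in subspaces of mixed Tsirelson spaces}, Studia Math. {\bf 172} (2006); arXiv:math/0306133.

\bibitem[LT2]{LT2} D. H. Leung, W.-K. Tang, {\em More mixed Tsirelson spaces that are not isomorphic to their modified versions}, Illinois J. Math. {\bf 52} (2008); arXiv:math/0601542.

\bibitem[LAT]{LAT} J. Lopez-Abad, S. Todorcevic, {\em Pre-compact families of finite sets of integers and weakly null sequences in Banach spaces}, Topology Appl. {\bf 156} (2009); arXiv:math/0510407.

\bibitem[OT]{OT} E. Odell, N. Tomczak-Jaegermann, {\em On certain equivalent norms on Tsirelson's space}, Illinois J. Math. {\bf 44} (2000), 51--71.

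\bibitem[OTW]{OTW} E. Odell, N. Tomczak-Jaegermann, R. Wagner, {\em Proximity to $\ell_1$ and distortion in asymptotic $\ell_1$ spaces}, J. Funct. Anal. {\bf 150} (1997), 101--145.

\bibitem[S]{S} Th. Schlumprecht, {\em An arbitrarily distortable Banach space}, Israel J. Math. {\bf 76} (1991), 81--95.

\end{thebibliography}
\end{document}
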